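\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Rep}{\mathrm{Rep}}

\numberwithin{equation}{section}

\title{Unitary Hopf algebras of type I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A unitary Hopf algebra is the group algebra of a finitely generated unimodular discrete quantum group. We determine which of these algebras are of type I, and so obtain a quantum version of Thoma's theorem. They are the ones that satisfy a polynomial identity. Up to finite index, they are exactly the Hopf $*$-subalgebras of the crossed products $\mathcal R(K)\rtimes\C\Phi$, where $K$ is a compact connected Lie group, $\Phi$ is a finite group acting on $K$, and the coproduct is modified by a unitary twist for $\Phi$.
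\end{abstract}

\section{introduction}

By a theorem of Thoma \cite{th}, the $C^*$-algebra of a discrete group is of type I exactly when the group is virtually abelian. These are also the groups whose complex group algebra satisfies a polynomial identity \cite{ip}. One would like a similar description of the unimodular discrete quantum groups of type I. In the finitely generated case their group algebras are the unitary Hopf algebras, that is, the Hopf $*$-algebras of compact matrix quantum groups of Kac type.

The search for a quantum Thoma theorem was started by Banica and Chirvasitu \cite{bc}, who showed that suitable virtual abelianness conditions produce matrix models. In the opposite direction, type I is known to imply coamenability \cite{cks}, but we know of no general structure theorem. The theory of \cite{brc} starts from a commutative normal Hopf subalgebra of finite index, and such a subalgebra need not exist: the quantum permutation algebra $A_s(4)$ is of type I \cite{bco} and has no commutative Hopf subalgebra except $\C$.

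The answer is known for one particular relation. Bichon and Dubois-Violette \cite{bd} proved that a noncommutative orthogonal Hopf algebra whose generators satisfy $abc=cba$ embeds in a crossed product $\mathcal R(G)\rtimes\C\mathbb Z_2$, with $G$ a compact group. Their construction was extended to other groups than $\mathbb Z_2$ in \cite{bny,bb2}, as a source of examples.

We show here that this construction, once twisted, accounts for every unitary Hopf algebra $A$ of type I. We prove the following.
\begin{enumerate}
\item $A$ is of type I if and only if it satisfies a polynomial identity.
\item This happens if and only if $A$ has a quotient $A^0$ of finite index that embeds in a twisted crossed product $(\mathcal R(K)\rtimes\C\Phi)^J$, with $K$ a compact connected Lie group and $\Phi$ a finite group. If $A$ has no non-trivial central idempotent, then $A^0=A$.
\item The algebra $A^0$ is a finite module over a Hopf subalgebra which is a cocycle deformation of the algebra of representative functions on a compact group.
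\end{enumerate}

The plan of the proof comes from \cite{bd}: find a finite-dimensional quotient that carries all the noncommutativity, then enlarge the Hopf algebra so that this quotient splits off as a crossed product. In \cite{bd} the quotient $\C\mathbb Z_2$ can be read off from the relations. Here it is extracted from a simple module of maximal dimension, and a trace inequality shows that it is a twisted group algebra. Modules of maximal dimension over Hopf algebras with a polynomial identity were studied by Brown and Goodearl \cite{bg}. We also borrow the filtration technique of Andruskiewitsch and Schneider \cite{as}, and the way Etingof and Gelaki \cite{eg1} pass from symmetric categories to twists.

Section 2 collects the background material. In Section 3 we prove (1) and construct $A^0$. The crossed product is built in Section 4, which contains the main theorem. Section 5 deals with comodules and with examples. Our general references are \cite{mo} for Hopf algebras, \cite{nt} for compact quantum groups and \cite{egno} for tensor categories.

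\section{preliminaries}

\subsection{Unitary Hopf algebras and their modules}
A \emph{unitary Hopf algebra} is a Hopf $*$-algebra $A$ generated as a $*$-algebra by the coefficients of a matrix corepresentation $u=(u_{ij})$ such that $u$ and $\overline u=(u_{ij}^*)$ are unitary. Its antipode satisfies $S^2=\id$ and its Haar state $h$ is a faithful trace. It embeds in its enveloping $C^*$-algebra $C^*(A)$, and in the von Neumann algebra $A''$ given by the GNS representation of $h$. We write $A^+=\ker\varepsilon$. The commutative examples are the algebras $\mathcal R(K)$ of representative functions on compact Lie groups.

By a module we always mean a finite-dimensional left module. A module is \emph{unitarizable} if it comes from a $*$-representation. Unitarizable modules are semisimple, and they are stable under tensor products and duals.

\begin{lemma}\label{trace}
Let $Y$ be a module and let $e_M\in\End_A(M\otimes Y)$ be idempotents, natural in the module $M$. Then $t_M=(\id\otimes\Tr)(e_M)$ belongs to $\End_A(M)$, and it acts on each composition factor $E$ of $M$ by the scalar ${\rm rank}(e_E)/\dim E$. The same holds with $Y\otimes M$ in place of $M\otimes Y$.
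\end{lemma}

\begin{proof}
Since $S^2=\id$, the evaluation and coevaluation maps of $Y$ are $A$-linear in either order. Hence $t_M$ is $A$-linear. It is natural in $M$, so it induces $t_E$ on $E$. This is a scalar operator whose trace is ${\rm rank}(e_E)$.
\end{proof}

\begin{definition}\label{index}
A quotient $p:A\to A^0$ of unitary Hopf algebras has finite index if there is a finite-dimensional $*$-representation $\rho:A\to\End(Y)$ such that
$$(\rho\otimes p)\Delta:A\longrightarrow\End(Y)\otimes A^0$$
is injective.
\end{definition}

For $A=\mathcal R(G)$ and $A^0=\mathcal R(G^0)$ this says that finitely many translates of $G^0$ cover $G$. In general it implies that the quantum coset space
$$A^{{\rm co}\,p}=\{a\in A\mid(\id\otimes p)\Delta(a)=a\otimes1\}$$
is finite-dimensional, because $\rho$ is injective on it.

\subsection{Twisted crossed products}
Let $\Phi$ be a finite group acting on a compact group $K$ by automorphisms. The crossed product $\mathcal R(K)\rtimes\C\Phi$ is a Hopf $*$-algebra, with the tensor product coalgebra structure. A \emph{unitary twist} for $\Phi$ is a unitary $J\in\C\Phi\otimes\C\Phi$ such that
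$$(J\otimes1)(\Delta\otimes\id)(J)=(1\otimes J)(\id\otimes\Delta)(J),\qquad(\varepsilon\otimes\id)(J)=(\id\otimes\varepsilon)(J)=1.$$
We denote by $(\mathcal R(K)\rtimes\C\Phi)^J$ the Hopf $*$-algebra with the same underlying $*$-algebra and with coproduct $J\Delta(\cdot)J^{-1}$. Every unitary fiber functor on $\Rep(\Phi)$ comes from a unitary twist, and the associated Hopf $*$-algebra is $(\C\Phi)^J$, see \cite[Chapter 3]{nt}.

\subsection{Yetter--Drinfeld modules}\label{yd}
Let $H_0$ be a finite-dimensional $C^*$-Hopf algebra. For a left Yetter--Drinfeld module $W$ over $H_0$ we write the coaction as $x\mapsto x_{(-1)}\otimes x_{(0)}$. The braiding is $c(x\otimes y)=x_{(-1)}\cdot y\otimes x_{(0)}$. We use three standard facts.

\begin{enumerate}
\item[(Y1)] The Drinfeld double of $H_0$ is a $C^*$-Hopf algebra with unitary $R$-matrix. So the finite-dimensional Yetter--Drinfeld modules form a unitary modular category of dimension $(\dim H_0)^2$. Its twist is, up to inversion, $\theta(x)=S(x_{(-1)})\cdot x_{(0)}$. By \cite[Theorem 3.2]{mu}, a symmetric fusion subcategory has dimension at most $\dim H_0$.

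\item[(Y2)] An $\mathbb N$-graded Hopf algebra with degree zero part $H_0$ is a bosonization $R\#H_0$, where $R=\bigoplus R_j$ is a graded Hopf algebra in Yetter--Drinfeld modules. The composite $R_1^{\otimes j}\to R_j\to R_1^{\otimes j}$ of product and iterated coproduct is the quantum symmetrizer, which is $1+c$ for $j=2$. See \cite{as}.

\item[(Y3)] Let $\sigma$ be a $2$-cocycle on $H_0$. The usual tensor equivalence between comodules over $H_0$ and over $H_0^\sigma$ lifts to Hopf bimodules, and to a braided equivalence $W\mapsto W^\sigma$ of Yetter--Drinfeld modules \cite{maoe}. Consequently, deforming $T(W)\#H_0$ by the pull-back of $\sigma$ along $T(W)\#H_0\to H_0$ gives $T(W^\sigma)\#H_0^\sigma$. Here $T(W)$ is the tensor algebra, with $W$ primitive.
\end{enumerate}

\section{Hopf algebras of type I}

We first show that the possible meanings of ``type I'' agree. The proof imitates the fact that a subset $Z$ of measure $>1/2$ in a compact group satisfies $ZZ^{-1}=G$.

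\begin{proposition}\label{pi}
For a unitary Hopf algebra $A$ the following are equivalent.
\begin{enumerate}
\item $C^*(A)$ is of type {\rm I}.
\item $A''$ is of type {\rm I}.
\item $A$ satisfies a polynomial identity.
\item The irreducible $*$-representations of $A$ have bounded finite dimension.
\end{enumerate}
\end{proposition}

\begin{proof}
The implications $(4)\Rightarrow(1)\Rightarrow(2)$ are clear. If (3) holds, $A$ satisfies a multilinear identity. This identity passes to the weak closure of $A$ in any irreducible $*$-representation, which gives (4).

Assume (2). The algebra $A''$ is finite of type I. So there are an integer $m$ and a central projection $z$ with $h(z)>1/2$ such that $A''z$ embeds in a product of matrix algebras of size at most $m$. Put $\mathfrak b=\{a\in A\mid az=0\}$. It is enough to show that $\Delta$ embeds $A$ in $A/\mathfrak b\otimes A/S(\mathfrak b)$.

Let $a\in A$ be such that $\Delta(a)\in\mathfrak b\otimes A+A\otimes S(\mathfrak b)$. The coproduct extends to $A''$, and $f=\Delta(z)(1\otimes z)$ is a product of commuting projections. From
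$$a\otimes1=\Delta(a_{(1)})(1\otimes S(a_{(2)}))$$
we get $f(a\otimes1)=0$, hence $(\id\otimes h)(f)\,a=0$. But $f\geq\Delta(z)+1\otimes z-1$, so $(\id\otimes h)(f)\geq(2h(z)-1)1$ is invertible. Thus $a=0$.
\end{proof}

\begin{definition}
A unitary Hopf algebra is of type {\rm I} if it satisfies the conditions of Proposition \ref{pi}. Its degree is the largest dimension of an irreducible $*$-representation.
\end{definition}

For the rest of this section, $A$ is of type I and degree $d$, and $X$ is an irreducible $*$-representation of dimension $d$. The irreducible $*$-representations separate the points of $A$. So by the Amitsur--Levitzki theorem $A$ satisfies the standard identity
$$s_{2d}(x_1,\dots,x_{2d})=\sum_{\tau\in S_{2d}}{\rm sgn}(\tau)\,x_{\tau(1)}\cdots x_{\tau(2d)}=0.$$
The next lemma is well known in the theory of polynomial identities. We include the short argument.

\begin{lemma}\label{stair}
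Every module is uniquely a direct sum $M'\oplus M''$, where all composition factors of $M'$ are isomorphic to $X$ and no composition factor of $M''$ is. If $M'\neq0$, the image of $A$ in $\End(M')$ is isomorphic to $M_d(C)$ for a commutative local algebra $C$.
\end{lemma}

\begin{proof}
Let $M$ be a module and $\Lambda$ the image of $A$ in $\End(M\oplus X)$. Lift the matrix units of the simple factor $\End(X)$ of $\Lambda/{\rm rad}\,\Lambda$ to matrix units $e_{ij}\in\Lambda$, and put $e=\sum e_{ii}$. For $x\in e_{dd}\Lambda(1-e)$ we have
$$0=s_{2d}(e_{11},e_{12},e_{22},\dots,e_{d-1,d},e_{dd},x)=e_{1d}x.$$
Hence $e\Lambda(1-e)=0$, and similarly $(1-e)\Lambda e=0$. So $e$ is central, and we take $M'=eM$. We have $e\Lambda\simeq M_d(C)$, where $C=e_{11}\Lambda e_{11}$ is local. For $a,b\in C$,
$$0=s_{2d}(a,b,e_{12},e_{22},\dots,e_{d-1,d},e_{dd})=(ab-ba)e_{1d},$$
so $C$ is commutative.
\end{proof}

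We now define the quotient that replaces the algebra $\C\mathbb Z_2$ of \cite{bd}. Consider the simple modules $E$ with $\Ext^1_A(\C,E)\neq0$. Let $\mathcal F$ be the set of composition factors of tensor products of such modules, the empty product $\C$ included. Let $I$ be the intersection of the annihilators of the members of $\mathcal F$, and put $L=A/I$.

\begin{proposition}\label{block}
\begin{enumerate}
\item Every $E\in\mathcal F$ is unitarizable and satisfies $E\otimes X\simeq X^{\oplus\dim E}$.
\item $I$ is a Hopf $*$-ideal, and $\dim L\leq d^2$.
\item Every module $M$ is uniquely the direct sum of a submodule $M_{\mathcal F}$ killed by a power of $I$ and a submodule with no composition factor in $\mathcal F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal F_X$ be the set of simple modules $E$ such that all composition factors of $E\otimes X$ are isomorphic to $X$. Such an $E$ satisfies
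$$\Hom_A(E,X\otimes X^*)\simeq\Hom_A(E\otimes X,X)\neq0,$$
so it is unitarizable. Therefore $E\otimes X\simeq X^{\oplus\dim E}$, and $E$ occurs $\dim E$ times in $X\otimes X^*$. This gives $\sum_{E\in\mathcal F_X}(\dim E)^2\leq d^2$. The set $\mathcal F_X$ contains $\C$ and the constituents of tensor products of its members.

Apply Lemma \ref{trace} to the projections $e_M$ of $M\otimes X$ onto the summand $(M\otimes X)'$ of Lemma \ref{stair}. The endomorphism $t_M$ acts on a composition factor $E$ by the scalar $d$ if $E\in\mathcal F_X$, and by a smaller scalar otherwise. Decomposing into generalized eigenspaces, we obtain, for simple modules $E_1,E_2$,
\begin{equation}\label{ext}
\Ext^1_A(E_1,E_2)=0\quad\text{if exactly one of $E_1,E_2$ lies in $\mathcal F_X$.}
\end{equation}
In particular $\mathcal F\subset\mathcal F_X$. This proves (1) and the bound in (2). By construction $I$ is a $*$-ideal and a coideal. It has finite codimension, so it is a Hopf ideal \cite{ni}. Hence $\mathcal F$ is stable under duals.

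For (3) we must show that if $\Ext^1_A(E_1,E_2)\neq0$ and one of the simple modules $E_1,E_2$ lies in $\mathcal F$, then so does the other. By \eqref{ext} both are unitarizable. Since $\Ext^1_A(\C,E_2\otimes E_1^*)\neq0$, the semisimple module $E_2\otimes E_1^*$ contains some $E\in\mathcal F$. Then $E_2\subset E\otimes E_1$ and $E_1\subset E^*\otimes E_2$, and we are done.
\end{proof}

As $A$ is finitely generated, the ideals $I^k$ have finite codimension. The modules killed by a power of $I$ are stable under tensor products and duals. So $\bigcap_kI^k$ is a Hopf $*$-ideal, and
$$A^0=A\big/\textstyle\bigcap_kI^k$$
is a unitary Hopf algebra.

\begin{proposition}\label{finiteindex}
The quotient $p:A\to A^0$ has finite index.
\end{proposition}

\begin{proof}
Put $m=d!$. The algebra maps $A\to M_m(\C)$ form an affine variety. Let $\mathcal V$ be the Zariski closure of the set of $*$-algebra maps, and let $\mathcal O$ be its ring of regular functions. Every irreducible $*$-representation has a multiple of dimension $m$, so the tautological map $A\to M_m(\mathcal O)$ is injective.

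Choose a $*$-representation $Y_i$ in each irreducible component of $\mathcal V$, with maximal ideal $\mathfrak m_i\subset\mathcal O$. By Krull's theorem $\bigcap_{i,k}\mathfrak m_i^k=0$. So the $A$-modules $(\mathcal O/\mathfrak m_i^k)^m$ form a faithful family. Let $M$ be one of them. All its composition factors occur in $Y=\bigoplus_iY_i$.

Apply Lemma \ref{trace} to the projections of $Y^*\otimes M$ onto $(Y^*\otimes M)_{\mathcal F}$. If $E$ is a composition factor of $M$, then $Y^*\otimes E$ contains $\C$, so $t_M$ acts on $E$ by a non-zero scalar. Hence $t_M$ is invertible. It factors as
$$M\longrightarrow Y\otimes(Y^*\otimes M)_{\mathcal F}\longrightarrow M,$$
so $M$ embeds in the tensor product of $Y$ with an $A^0$-module. Therefore the kernel of $A\to\End(Y)\otimes A^0$ kills each $M$, and is zero.
\end{proof}

The graded algebra $\bigoplus_jI^j/I^{j+1}$ is a Hopf algebra with degree zero part $L$. So $I^j/I^{j+1}$ is a Hopf module over $L$, and is free as a right $L$-module. Let $r_j$ be its rank, and put $n=r_1$. The following lemma bounds these ranks by those of a polynomial algebra.

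\begin{lemma}\label{growth}
We have $r_0+r_1+\dots+r_k\leq\binom{n+k}{k}$ for all $k\geq1$.
\end{lemma}

\begin{proof}
Lift the normalized integral of $L$ to an idempotent $e\in A/I^{k+1}$, and consider the module $M=(A/I^{k+1})e$. We have $\dim I^jM/I^{j+1}M=r_j$ for $j\leq k$.

All composition factors of $M\otimes X$ are isomorphic to $X$. By Lemma \ref{stair}, $A$ acts on it through an algebra $M_d(C)$, where $C$ is commutative and local, with maximal ideal $\mathfrak m$. Thus $M\otimes X=\C^d\otimes N$ for a faithful $C$-module $N$, and $\dim N=\dim M$.

Since $X\otimes X^*$ is semisimple, any module $M_1$ killed by a power of $I$ satisfies
$$\Hom_A(M_1\otimes X,X)\simeq\Hom_A(M_1/IM_1,X\otimes X^*)\simeq\Hom_A((M_1/IM_1)\otimes X,X).$$
By Proposition \ref{block}(1), this space has dimension $\dim M_1/IM_1$. Taking $M_1=M$ shows that $N$ is cyclic, so $N\simeq C$. The maximal submodule $IM\otimes X$ then corresponds to $\mathfrak m$, and taking $M_1=IM$ gives $\dim\mathfrak m/\mathfrak m^2=n$. Finally the modules $(I^jM/I^{j+1}M)\otimes X$ are semisimple, so $\mathfrak m^{k+1}=0$. Hence $C$ is spanned by the monomials of degree at most $k$ in $n$ commuting elements, and $\dim M=\dim C\leq\binom{n+k}{k}$.
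\end{proof}

\section{The main construction}

We keep the notation of the previous section, and pass to the dual. Put
$$H_k=(A/I^{k+1})^*,\qquad H=\bigcup_kH_k.$$
Then $H$ is a Hopf $*$-subalgebra of the finite dual $A^\circ$, for the involution $x^*(a)=\overline{x(S(a)^*)}$. The $H_k$ form a Hopf algebra filtration, and $H_0=L^*$. By (Y2) we have ${\rm gr}\,H=R\#H_0$, with $\dim R_j=r_j$. We let $H_0$ act on $H$ by $y\cdot x=y_{(1)}xS(y_{(2)})$.

\begin{lemma}\label{W}
There is a $*$-stable subspace $W\subset H_1$ with the following properties.
\begin{enumerate}
\item $W$ is a Yetter--Drinfeld module over $H_0$, for the above action and a coaction such that
\begin{equation}\label{prim}
\Delta(x)=x\otimes1+x_{(-1)}\otimes x_{(0)},\qquad x\in W.
\end{equation}
\item The natural map $W\to H_1/H_0$ is an isomorphism onto $R_1$.
\item Every simple $H_0$-comodule occurs in a tensor power of $W$.
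\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak p\subset H_1$ be the space of functionals on $A$ that vanish on $1$ and on $IA^+$. It is the dual of the $L$-module $A^+/IA^+$, hence a left $H_0$-comodule, and the coaction is $x\mapsto\Delta(x)-x\otimes1$. For $x\in\mathfrak p$ and $y\in H_0$ we have
$$\Delta(y\cdot x)=(y\cdot x)\otimes1+y_{(1)}x_{(-1)}S(y_{(3)})\otimes y_{(2)}\cdot x_{(0)}.$$
So $\mathfrak p$ is a Yetter--Drinfeld module, with submodule $\mathfrak p\cap H_0=H_0^+$. Both spaces are $*$-stable.

By (Y1) there is a Yetter--Drinfeld projection $\mu:\mathfrak p\to H_0^+$. Since $\Delta$ is a $*$-map and $(y\cdot x)^*=S(y^*)\cdot x^*$, the map $x\mapsto\mu(x^*)^*$ is another one. Let $W$ be the kernel of the average of these two projections. It is $*$-stable and satisfies (1). It is dual to the $L$-module $V=I/IA^+$, which has dimension $n$. By \eqref{prim} it embeds in $R_1$, and (2) follows.

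Let $E$ be a simple module with $\Ext^1_A(\C,E)\neq0$. There is an $A$-linear map $A^+\to E$ which is not of the form $a\mapsto a\xi$. It factors through $A^+/IA^+$, because $E\in\mathcal F$. It does not factor through $L^+$, because $L$ is semisimple. So $E$ is a quotient of $V$. By the definition of $\mathcal F$, every simple $L$-module therefore occurs in a tensor power of $V$. This is (3).
\end{proof}

The next result is the key point of the proof. It plays here the role that the commutativity of the even part plays in \cite{bd}.

\begin{proposition}\label{symmetric}
The twist $\theta$ is the identity on $W$, and the braiding $c$ of $W\otimes W$ satisfies $c^2=1$.
\end{proposition}

\begin{proof}
For $x\in W$, formula \eqref{prim} gives $S(x)=-S(x_{(-1)})x_{(0)}$. Applying $S$ again, we get
$$x=S^2(x)=S(x_{(-1)})\,x_{(0)}\,S^2(x_{(-2)})=S(x_{(-1)})\cdot x_{(0)}=\theta(x).$$
We have $c^{-1}(y\otimes x)=x_{(0)}\otimes S(x_{(-1)})\cdot y$, and hence
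$$\Tr(c^{-1})=\Tr(\theta)=n.$$
Put $m=\dim\ker(1+c)$. By (Y2) the operator $1+c$ factors through $R_2$, and Lemma \ref{growth} gives $r_2\leq n(n+1)/2$. So $m\geq n(n-1)/2$.

By (Y1), $c$ is unitary for a suitable inner product. The operator $c^{-1}$ has $m$ eigenvalues equal to $-1$, and $n^2-m$ other eigenvalues of modulus one. Therefore
$$n=\Tr(c^{-1})\leq(n^2-m)-m\leq n.$$
Equality forces all the other eigenvalues to be $1$.
\end{proof}

\begin{proposition}\label{group}
\begin{enumerate}
\item There are a finite group $\Phi$, a unitary twist $J$ for $\Phi$, and a Hopf $*$-algebra isomorphism $L\simeq(\C\Phi)^J$ with the following property. If $\sigma$ is the cocycle on $H_0$ defined by $J^{-1}$, so that $H_0^\sigma=\mathcal R(\Phi)$, then $\mathcal R(\Phi)$ acts trivially on $W^\sigma$.
\item The algebra $H$ is generated by $H_0$ and $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
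Let $\mathcal T$ be the fusion category of unitary Yetter--Drinfeld modules generated by $W$. By Proposition \ref{symmetric} it is symmetric with trivial twist. By the Doplicher--Roberts theorem \cite{dr}, it is equivalent to $\Rep(\Phi)$ as a symmetric $C^*$-tensor category, for some finite group $\Phi$.

The forgetful functor from $\mathcal T$ to $H_0$-comodules is surjective by Lemma \ref{W}(3), and $\dim\mathcal T\leq\dim H_0$ by (Y1). A surjective tensor functor between fusion categories does not increase the dimension, and it preserves the dimension only if it is an equivalence \cite[Section 6.3]{egno}. So our functor is an equivalence. Thus $L$ is the Hopf $*$-algebra of a unitary fiber functor on $\Rep(\Phi)$, that is, $L\simeq(\C\Phi)^J$.

Composing with the equivalence in (Y3), we obtain a braided functor from $\Rep(\Phi)$ to Yetter--Drinfeld modules over $\mathcal R(\Phi)$ which is the identity on the underlying comodules. So for every $\mathcal R(\Phi)$-comodule $U$, the map
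$$U\otimes W^\sigma\to W^\sigma\otimes U,\qquad\xi\otimes x\mapsto\xi_{(-1)}\cdot x\otimes\xi_{(0)}$$
is the flip. This means that the action on $W^\sigma$ is trivial, and (1) is proved.

Let $R'\subset R$ be the subalgebra generated by $R_1\simeq W$. By (Y2), $\dim R'_j$ is at least the rank of the quantum symmetrizer on $W^{\otimes j}$. The image of this operator corresponds in $\Rep(\Phi)$ to the $j$-th symmetric power of a representation of dimension $n$. Therefore $\sum_{j\leq k}\dim R'_j\geq\binom{n+k}{k}$, and Lemma \ref{growth} gives $R'=R$. So ${\rm gr}\,H$ is generated by $H_0$ and $W$, and the same follows for $H$.
\end{proof}

We can now prove the main result. We do not try to split the quotient map $A^0\to L$. As in \cite{bd}, we embed $A^0$ in a larger Hopf algebra in which it splits.

\begin{theorem}\label{main}
For a unitary Hopf algebra $A$ the following are equivalent.
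\begin{enumerate}
\item $A$ is of type {\rm I}.
\item There are a quotient $A\to A^0$ of finite index, a compact connected Lie group $K$, a finite group $\Phi$ acting on $K$, a unitary twist $J$ for $\Phi$, and an embedding of Hopf $*$-algebras
$$A^0\hookrightarrow(\mathcal R(K)\rtimes\C\Phi)^J.$$
\end{enumerate}
If $A$ has degree $d$, one can take $|\Phi|\leq d^2$.
\end{theorem}

\begin{proof}
Assume (2). The algebra $\mathcal R(K)\rtimes\C\Phi$ embeds in $M_{|\Phi|}(\mathcal R(K))$. So $A$ embeds in $\End(Y)\otimes M_{|\Phi|}(\mathcal R(K))$ and satisfies a polynomial identity.

Assume (1). We take $A^0$ as in Proposition \ref{finiteindex}, and $\Phi$, $J$ as in Proposition \ref{group}. Then $|\Phi|=\dim L\leq d^2$. The embedding is constructed in three steps.

Step 1. We enlarge $A^0$. Put $\widetilde H=T(W)\#H_0$. The involutions of $W$ and $H_0$ make it a Hopf $*$-algebra, because $(y\cdot x)^*=S(y^*)\cdot x^*$. By \eqref{prim}, the inclusions of $W$ and $H_0$ in $H$ define a Hopf $*$-algebra map $\widetilde H\to H$. It is surjective by Proposition \ref{group}(2). Its transpose $A\to\widetilde H^\circ$ thus has kernel $\bigcap_kI^k$, and embeds $A^0$ in $\widetilde H^\circ$.

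The projection $\widetilde H\to H_0$ embeds $L$ in $\widetilde H^\circ$ as a Hopf $*$-subalgebra. Restriction to $H_0$ is a Hopf $*$-algebra retraction $\pi:\widetilde H^\circ\to L$. Let $\widetilde A\subset\widetilde H^\circ$ be the subalgebra generated by $A^0$ and $L$. It is a unitary Hopf algebra.

Step 2. We remove the twist. Since $J\in L\otimes L$, we can give $\widetilde H^\circ$ the new coproduct $\Delta'=J^{-1}\Delta(\cdot)J$. The result is the finite dual of the deformation of $\widetilde H$ by $\sigma$. By (Y3) this deformation is $T(W^\sigma)\#\mathcal R(\Phi)$.

The action on $W^\sigma$ is trivial. So $T(W^\sigma)$ is an ordinary connected cocommutative Hopf algebra, on which $\Phi$ acts, and $T(W^\sigma)\#\mathcal R(\Phi)$ is the corresponding smash coproduct. Dualizing, we get
$$(\widetilde H^\circ,\Delta')=D\rtimes\C\Phi,\qquad D=T(W^\sigma)^\circ,$$
where $\C\Phi$ is the subalgebra $L$. The algebra $D$ is commutative. It has no non-trivial idempotent, since the dual of a connected coalgebra is local. It is the algebra of coinvariants for $(\id\otimes\pi)\Delta'$, so it is $*$-stable.

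The algebra $\widetilde A$ contains $L$, so it is also a Hopf $*$-subalgebra for $\Delta'$. In particular it is a graded subalgebra for the $\Phi$-grading given by $(\id\otimes\pi)\Delta'$. As it contains $\Phi$, we obtain
$$(\widetilde A,\Delta')=C\rtimes\C\Phi,\qquad C=\widetilde A\cap D.$$

Step 3. We identify $C$. The map $\Delta'$ extends to $C^*(\widetilde A)$. So the closure of $C$ in $C^*(\widetilde A)$ is the algebra of continuous functions on a compact semigroup $K$. This semigroup embeds in the group of characters of the Hopf algebra $C$, so it is a compact group. Being a dense Hopf $*$-subalgebra of $C(K)$, the algebra $C$ equals $\mathcal R(K)$.

Write finitely many generators of $\widetilde A$ in the form $\sum_{g\in\Phi}c_gg$ with $c_g\in C$. The $\Phi$-translates of the elements $c_g$ generate $C$, so $K$ is a Lie group. It is connected because $C$ has no non-trivial idempotent. The action of $\Phi$ on $C$ comes from an action on $K$. Restoring the coproduct $\Delta$, we conclude that
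$$A^0\subset\widetilde A=(\mathcal R(K)\rtimes\C\Phi)^J.\qedhere$$
\end{proof}

The algebra $A^0$ is in fact a direct factor of $A$, which gives the following consequence.

\begin{corollary}\label{connected}
Let $A$ be a unitary Hopf algebra with no non-trivial central idempotent. Then $A$ is of type {\rm I} if and only if it is isomorphic to a Hopf $*$-subalgebra of some $(\mathcal R(K)\rtimes\C\Phi)^J$ as in Theorem \ref{main}.
\end{corollary}

\begin{proof}
Let $p:A\to A^0$ have finite index. Then $B=A^{{\rm co}\,p}$ is a finite-dimensional $C^*$-algebra, so $B^+=Be=eB$ for a projection $e\in B^+$. Since $A^0$ is cosemisimple, $A$ is faithfully coflat over it. By \cite[Theorem 2]{ta}, $\ker p$ is generated by $B^+$ as a one-sided ideal. Taking adjoints, we get $\ker p=Ae=eA$. So $e$ is central in $A$. As $\varepsilon(e)=0$, we have $e=0$ and $A=A^0$. Now apply Theorem \ref{main}.
\end{proof}

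\begin{remark}{\rm
Suppose that the Hopf algebra of an arbitrary compact matrix quantum group satisfies a polynomial identity. Then its finite-dimensional $*$-representations separate points, and the quantum group is of Kac type \cite{so}. So Theorem \ref{main} describes all compact matrix quantum groups with a polynomial identity. It says nothing about non-Kac quantum groups of type I, such as $SU_q(2)$, and our proof uses finite generation.}
\end{remark}

\section{Representation theory}

In Thoma's theorem the abelian subgroup of finite index corresponds to a commutative Hopf subalgebra. We show that $A^0$ has such a subalgebra, up to a cocycle deformation.

\begin{theorem}\label{virtual}
Let $A$ be a unitary Hopf algebra of type {\rm I}. Then $A^0$ is a finitely generated module over a Hopf $*$-subalgebra $A_1$ whose category of comodules is symmetric. As a Hopf algebra, $A_1$ is a $2$-cocycle deformation of $\mathcal R(K_1)$ for some compact group $K_1$.
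\end{theorem}

\begin{proof}
We use the notation of Section 4. The equivalence between $\mathcal T$ and the category of $H_0$-comodules gives a cotriangular form $\beta$ on $H_0$, and the action on $W$ is induced from the coaction by $\beta$. So the radical $\mathfrak r$ of $\beta$, which is a Hopf ideal, acts as zero on $W$. The form induced on $H_0/\mathfrak r$ is non-degenerate. Its inverse tensor is a triangular structure on $H_0/\mathfrak r$ (see \cite{ra}), which induces the coaction on $W$ from the action. The braided Hopf algebra $T(W)$ is cocommutative, so the quotient
$$\overline H=T(W)\#(H_0/\mathfrak r)$$
of $\widetilde H$ is triangular \cite{ma}. Therefore $\widetilde A_1=\widetilde A\cap\overline H^{\,\circ}$ is cotriangular, and so is $A_1=A^0\cap\widetilde A_1$. A Hopf subalgebra of a unitary Hopf algebra is automatically $*$-stable.

The $\pi$-coinvariants of $\widetilde A$ are the $f\in\widetilde A$ such that $f(xy)=f(x)\varepsilon(y)$ for $x\in\widetilde H$ and $y\in H_0$. They vanish on $T(W)\mathfrak r$, so they lie in $\widetilde A_1$. Since $\pi$ is a retraction onto $L$, we get $\widetilde A=L\widetilde A_1$.

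Call two simple $\widetilde A$-comodules $U,U'$ equivalent if $\overline U\otimes U'$ contains a non-zero $\widetilde A_1$-comodule. By Frobenius reciprocity this is an equivalence relation. As $\widetilde A=L\widetilde A_1$, every class contains an $L$-comodule, so there are finitely many classes. If $U$ and $U'$ are equivalent $A^0$-comodules, then $U'\subset U\otimes U''$ for an $\widetilde A_1$-comodule $U''\subset\overline U\otimes U'$, and $U''$ is an $A_1$-comodule. Hence the coefficients of finitely many comodules generate $A^0$ as a right $A_1$-module.

Finally $A_1$ is cotriangular with $S^2=\id$. By \cite{eg2} it is a cocycle deformation of the algebra of regular functions on a pro-algebraic group. This group is pro-reductive because $A_1$ is cosemisimple, so it is the complexification of a compact group $K_1$.
\end{proof}

When $A$ has no non-trivial central idempotent, this applies to $A$ itself. We do not know whether it does so in general.

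\begin{example}{\rm
Let $A=\C\Gamma$ be of type I, with $\Gamma$ a finitely generated group. Then $A^0=\C[\Gamma/N]$ for a finite normal subgroup $N$, and $A_1$ is the algebra of an abelian subgroup of finite index in $\Gamma/N$. A finitely generated group which is finite-by-(virtually abelian) is virtually abelian. So we recover Thoma's theorem for finitely generated groups.}
\end{example}

\begin{example}{\rm
For the half-liberated algebra $A_o^*(n)$, the embedding $v_{ij}\mapsto u_{ij}s$ of \cite{bd} into $\mathcal R(U_n)\rtimes\C\mathbb Z_2$ is an instance of Theorem \ref{main}, with $A^0=A$ and $J=1\otimes1$.}
\end{example}

\begin{example}{\rm
The twist cannot be omitted. The algebra $A=A_s(4)$ is of type I \cite{bco}, is noncommutative, and has the fusion rules and dimensions of $SO_3$. So its Gelfand--Kirillov dimension is $3$, and its only Hopf subalgebras are $\C$ and $A$. By the classification in \cite{bb1}, its proper quotients have Gelfand--Kirillov dimension at most $1$. Hence none of them has finite index, and $A^0=A$.

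Suppose that $A$ embeds in an untwisted crossed product $\mathcal R(K)\rtimes\C\Phi$. Then $A\cap\mathcal R(K)$ is a commutative Hopf subalgebra of $A$. It contains the coefficients of $U\otimes\overline U$ for every simple comodule $U$, so it is different from $\C$. This is a contradiction.}
\end{example}

\end{document}
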